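# Level spacing and Poisson statistics for continuum random Schrödinger operators at all energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dietlein and Elgart proved a level-spacing estimate, simplicity of eigenvalues and Poisson statistics for the alloy-type Anderson model on $\mathbb R^d$, below a threshold energy determined by the single-site potential. We remove the threshold. We prove level-spacing and Minami-type estimates at all energies, and deduce simplicity and Poisson statistics throughout the localized regime. Below the threshold we prove Minami's estimate up to a logarithmic factor. The single-site density need only be bounded.

## 1. Introduction

Let $d\ge2$ and
$$H=-\Delta+\sum_{k\in\mathbb Z^d}\omega_kV_k,\qquad V_k=V_0(\cdot-k).$$
We assume the following throughout.

* $V_0\ge0$ is bounded, is supported in a cube of side $D$, and is bounded below by a positive constant on some ball.
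* $V:=\sum_kV_k$ satisfies $0<V_-\le V\le V_+$.
* The $\omega_k$ are i.i.d. with a bounded density supported in $[0,1]$.

These are the standing assumptions of Dietlein and Elgart [DE], after division by the coefficient of the Laplacian.

All cubes are axis-parallel. For an open cube $\Lambda$ of side $L$, let $H_\Lambda$ be the Dirichlet restriction, $P_I=\mathbf 1_I(H_\Lambda)$ and $N_I=\operatorname{tr}P_I$. Let $\operatorname{spac}_E$ be the least distance between two eigenvalues of $H_\Lambda$ in $(-\infty,E]$, counted with multiplicity. Put
$$E_*=\frac{\pi^2V_-}{2D^2\lceil D\rceil^d\|V_0\|_\infty}.\tag{1.1}$$

### Previous results

For the lattice model, Minami [M] proved $\mathbb P(N_I\ge2)\le C(L^d|I|)^2$ and deduced Poisson statistics. His proof needs rank-one single-site potentials. Klopp [K2] treated continuum models in dimension one. A multidimensional continuum version was claimed in [CGK], but the erratum to that paper withdraws the proof. Hislop and Krishna [HK] obtained compound Poisson limits in the localized regime.

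To my knowledge, the best results for $d\ge2$ are those of [DE]. Their threshold $E_{\rm sp}$ is (1.1) with $(2D+1)^d$ in place of $\lceil D\rceil^d$. (Their parameter $R$ enters their proof as the side of a cube containing $\operatorname{supp}V_0$.) For $E<E_{\rm sp}$, and assuming localization, they prove
$$\mathbb P(\operatorname{spac}_E<\delta)\le CL^{2d}\exp\big(-|\log\delta|^{1/(9d)}\big).\tag{1.2}$$
For a Lipschitz density bounded below, they prove without localization that, for every $K$,
$$\mathbb P(\operatorname{spac}_E<\delta)\le C_KL^{2d}|\log\delta|^{-K},\qquad \mathbb P(N_I\ge2)\le C_KL^{4d}|I|\,\big|\log|I|\big|^{-K}.\tag{1.3}$$
The second bound holds below $E_{\rm sp}V_-/V_+$. They deduce simplicity and Poisson statistics in the corresponding localized low-energy ranges.

### New results

**Theorem A (all energies).** For every $E_0>0$ there are $C,L_0$ such that, for $L\ge L_0$ and every interval $I\subset(-\infty,E_0]$ with $|I|\le L^{-8d}$,
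$$\mathbb E\big[N_I\mathbf 1_{N_I\ge2}\big]\le C\,\frac{L^d|I|}{\big|\log|I|\big|}.\tag{1.4}$$
Moreover, $\mathbb P(\operatorname{spac}_{E_0}<\delta)\le CL^d/|\log\delta|$ for all $0<\delta\le1/4$.

**Theorem B (Minami's estimate up to logarithms).** Let $E_0<E_*$ and $b=6d+12$. For $L\ge1$, intervals $I\subset(-\infty,E_0]$ with $|I|\le1/2$, and $0<\delta\le1/4$,
$$\mathbb P(N_I\ge2)\le C(L^d|I|)^2\big|\log|I|\big|^{b},\qquad \mathbb P(\operatorname{spac}_{E_0}<\delta)\le CL^{2d}\delta|\log\delta|^b .$$

Neither theorem assumes localization. Theorem B improves all three bounds in (1.2) and (1.3) by a power of $\delta$ or $|I|$. Above $E_*$ we obtain only the logarithmic gain (1.4), but this suffices for the applications.

Let $\chi_x$ be the indicator of the unit cube centred at $x$. Call a bounded open interval $J$ *localized* if, for $\Lambda$ any cube or $\mathbb R^d$ and for $x,y\in\Lambda$,
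$$\mathbb E\sup_{|g|\le1}\|\chi_xg(H_\Lambda)P_J\chi_y\|\le Ce^{-c\operatorname{dist}_\Lambda(x,y)}.\tag{1.5}$$
Here $\operatorname{dist}_\Lambda(x,y)=\min\{|x-y|,\operatorname{dist}(x,\Lambda^c)+\operatorname{dist}(y,\Lambda^c)\}$. This is the standard output of the fractional moment method, and it implies pure point spectrum in $J$ [AENSS, Theorem 1.1].

**Theorem C.** Let $J$ be any localized interval.

1. Almost surely, all eigenvalues of $H$ in $J$ are simple.
2. Suppose the integrated density of states $\mathcal N$ has a derivative $n(E)>0$ at $E\in J$. Let $\lambda_j$ be the eigenvalues of $H_\Lambda$ for $\Lambda=(-L/2,L/2)^d$. Then $\sum_j\delta_{L^d(\lambda_j-E)}$ converges in distribution, as $L\to\infty$, to the Poisson process of intensity $n(E)\,dx$.

For example, take uniformly distributed $\omega_k$ and replace $V_0$ by $\lambda V_0$. This leaves $E_*$ unchanged, while large disorder $\lambda$ localizes any prescribed bounded interval [AENSS, §5].

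### Method and conventions

Section 2 shows that nearly degenerate states are unlikely to have different mass profiles. Below $E_*$ two states always have different profiles, which gives Theorem B.

At higher energies we must also exclude pairs with the same profile. We fix the energy and study the values of one coupling constant at which it is an eigenvalue. We continue the distant couplings to complex values, where they act as a weak absorber. In the resulting scattering problem, a distant bump is almost a rank-one perturbation and splits degeneracies. A potential-theoretic argument carries this information back to real couplings.

Constants may depend on the model and on $E_0$. We write $\mathbb C_\pm$ for the open half-planes. We use the Weyl bound $N_{(-\infty,E_0]}\le CL^d$ and unique continuation for bounded potentials. We also use the following result.

> **Scale-free unique continuation** [RV, Theorem 2.1]. Divide a cube of odd integer side into unit cubes, and choose a ball of a fixed radius in each. If a real $\psi$ in the domain of the Dirichlet Laplacian satisfies $|\Delta\psi|\le K|\psi|$, then the balls carry at least $c\|\psi\|^2$ of its mass. Here $c>0$ depends only on $d$, $K$ and the radius.

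## 2. Averaging over two couplings

For $\psi\ne0$ in $L^2(\Lambda)$ put
$$p_k(\psi)=\langle\psi,V_k\psi\rangle,\qquad \pi_k(\psi)=\frac{p_k(\psi)}{\langle\psi,V\psi\rangle}.$$
Thus $\pi(\psi)$ is a probability vector. Define
$$\Theta_I=\sup\big\{\|\pi(\psi)-\pi(\phi)\|_{\ell^1}:\ \psi,\phi\in\operatorname{ran}P_I\setminus\{0\}\big\},$$
with $\Theta_I=0$ if $P_I=0$.

**Lemma 2.1.** Let $\Lambda$ be a cube or $\mathbb R^d$, and let $B$ be a union of two cubes of fixed size.

(a) For fixed $E_1\ge1$ and all $p\in\mathbb N$, the operator $\mathbf 1_BP_{[0,E_1]}$ is within $Ce^{-p}$ of an operator of rank at most $Cp^{d+1}$.

(b) If $\operatorname{Re}z\le E_0$ and $z\notin\sigma(H_\Lambda)$, then $\mathbf 1_B(H_\Lambda-z)^{-1}\mathbf 1_B=F+S$, where
$$\|S\|\le\frac1{4V_+},\qquad\operatorname{rank}F\le C\log^{d+1}\big(2+\|(H_\Lambda-z)^{-1}\|\big).$$

*Proof.* We iterate Caccioppoli's inequality, as in [BH]. For (a) it suffices to treat one cube $B$ of integer side. Extend functions by zero outside $\Lambda$. For $0\le j\le p$, let $B_j$ be $B$ enlarged by $1-j/p$ on every side. Tile $B_0$ by cubes of side $1/(qp)$, where $q\in\mathbb N$.

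On a subspace of $\operatorname{ran}P_{[0,E_1]}$ of codimension at most $Cq^dp^{d+1}$, every $\phi=H_\Lambda^m\psi$ with $m<p$ has mean zero on every tile. The inequalities of Poincaré and Caccioppoli then give
$$\|\phi\|_{L^2(B_{j+1})}\le\frac C{qp}\|\nabla\phi\|_{L^2(B_{j+1})}\le\frac Cq\big(\|\phi\|_{L^2(B_j)}+\|H_\Lambda\phi\|_{L^2(B_j)}\big).$$
For a large fixed $q$, the quantity $\max_{m\le p-j}E_1^{-m}\|H_\Lambda^m\psi\|_{L^2(B_j)}$ therefore decreases by a factor $e$ at each step. Hence $\|\mathbf 1_B\psi\|\le e^{-p}\|\psi\|$ on this subspace, which proves (a).

For (b), split the resolvent at $E_1=E_0+1+8V_+$. The high-energy part has norm at most $1/(8V_+)$. Apply (a) to the low-energy part. ∎

**Proposition 2.2.** For any $E_0>0$, $L\geq1$, and $I=[E-\delta,E+\delta]$ with $E\le E_0$ and $\delta\le1/4$,
$$\mathbb E\,\Theta_I\le CL^{2d}\delta^2|\log\delta|^b.$$

The proof uses a two-variable Jacobian, an idea from Klopp's decorrelation estimates [K1]. We apply it to the resolvent.

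*Proof.* Fix $k\ne l$ and all couplings except $x=(\omega_k,\omega_l)\in[0,1]^2$. Write $H_\Lambda=H_0+q_x$ with $q_x=x_1V_k+x_2V_l$, and set
$$G_x=(H_0+q_x-E-i\delta)^{-1},\qquad\mathcal R(x)=\delta G_x.$$
Then $\|\mathcal R\|\le1$. Define
$$\mathcal J\mathcal R=\sup_{f,g}\left|\det\frac{\partial(f\circ\mathcal R,\,g\circ\mathcal R)}{\partial x}\right|,$$
where $f,g$ range over real-linear functionals of norm at most one on the bounded operators. We first show that
$$\int_{[0,1]^2}\mathcal J\mathcal R\,dx\le C|\log\delta|^b.\tag{2.1}$$

*Rational approximation.* Let $B$ contain both bump supports. By Lemma 2.1, $\mathcal G:=\mathbf 1_BG_0\mathbf 1_B=F+S$ with $r:=\operatorname{rank}F\le C|\log\delta|^{d+1}$. With $A_x=(1+Sq_x)^{-1}$, the resolvent identity gives
$$G_x=G_0-G_0q_x(1+A_xFq_x)^{-1}A_x\mathbf 1_BG_0.\tag{2.2}$$
Here $(1+A_xFq_x)^{-1}=(1-\mathbf 1_BG_xq_x)(1+Sq_x)$ has norm at most $C/\delta$. All factors in (2.2), and their first derivatives, are bounded by fixed powers of $1/\delta$.

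Replace $A_x$ in (2.2) by its Neumann series truncated at order $C|\log\delta|$. Since $\|Sq_x\|\le1/4$, a large $C$ gives an approximation $\tilde G$ with $\|\tilde G-G\|_{C^1}\le\delta$. The remaining inverse reduces to the inverse of an $r\times r$ polynomial matrix.

By Cramer's rule, $\tilde{\mathcal R}=\delta\tilde G$ is an operator-valued polynomial divided by a real scalar polynomial with no zeros on the square. Both have degree at most $m=C|\log\delta|^{d+2}$. Moreover $\|\tilde{\mathcal R}\|\le2$ and $|\mathcal J\mathcal R-\mathcal J\tilde{\mathcal R}|\le C$.

*Area bound.* The values of $\tilde{\mathcal R}$ lie in a real subspace of dimension at most $(m+1)^2$. Let $f_j$ be the coordinate functionals of an Auerbach basis of this subspace. Each $f_j$ has norm one, and every functional of norm at most one is a combination of the $f_j$ with coefficients in $[-1,1]$.

Each map $(f_j\circ\tilde{\mathcal R},f_{j'}\circ\tilde{\mathcal R})$ takes values in $[-2,2]^2$. By Bézout's theorem, each value has at most $m^2$ preimages with nonzero Jacobian. The area formula gives $\int\mathcal J\tilde{\mathcal R}\le16(m+1)^4m^2$, which proves (2.1).

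*Conclusion.* Fix $x$ and a unit vector $\psi\in\operatorname{ran}P_I$. The functional
$$f_\psi(X)=\tfrac12\operatorname{Re}\big\langle(\mathcal R(x)^*)^{-1}\psi,\ X\mathcal R(x)^{-1}\psi\big\rangle$$
has norm at most one. Since $\partial_{\omega_k}\mathcal R=-\delta^{-1}\mathcal RV_k\mathcal R$, we have $f_\psi(\partial_{\omega_k}\mathcal R)=-p_k(\psi)/(2\delta)$, and likewise for $l$. Thus (2.1) gives
$$\mathbb E\sup_{\psi,\phi}|p_k(\psi)p_l(\phi)-p_l(\psi)p_k(\phi)|\le C\delta^2|\log\delta|^b,$$
where the supremum is over unit vectors in $\operatorname{ran}P_I$. Finally,
$$\|\pi(\psi)-\pi(\phi)\|_{\ell^1}\le V_-^{-2}\sum_{k,l}|p_k(\psi)p_l(\phi)-p_l(\psi)p_k(\phi)|,$$
and only $CL^{2d}$ pairs contribute. ∎

**Proof of Theorem B.** We use the Neumann-gap idea of [DE]. Suppose $N_I\ge2$. Choose real $\psi_1,\psi_2\in\operatorname{ran}P_I$ that are orthonormal for $\langle\cdot,V\cdot\rangle$. The matrices $X_k=(\langle\psi_j,V_k\psi_{j'}\rangle)_{j,j'}$ sum to the identity.

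Comparing the profiles of $\psi_1,\psi_2$, and then of $\psi_1\pm\psi_2$, gives
$$\sum_k|X_k^{11}-X_k^{22}|\le\Theta_I,\qquad2\sum_k|X_k^{12}|\le\Theta_I.$$
Hence $\sum_k\lambda_{\min}(X_k)\ge1-\Theta_I$.

Let $Q_k$ be the translates of a cube of side $D$ containing $\operatorname{supp}V_0$. Some combination $c_1\psi_1+c_2\psi_2$ with $c_1^2+c_2^2=1$ has mean zero on the box $Q_k\cap\Lambda$. Poincaré's inequality gives
$$\lambda_{\min}(X_k)\le\|V_0\|_\infty\frac{D^2}{\pi^2}\int_{Q_k\cap\Lambda}\big(|\nabla\psi_1|^2+|\nabla\psi_2|^2\big).$$
Almost every point lies in at most $\lceil D\rceil^d$ of the $Q_k$, and $\|\nabla\psi_j\|^2\le E_0/V_-$. Summing over $k$ yields $\Theta_I\ge1-E_0/E_*$.

The first bound now follows from Proposition 2.2 and Markov's inequality. For the second, cover $[0,E_0]$ by $O(1/\delta)$ intervals of length at most $2\delta$, such that any two points at distance less than $\delta$ lie in a common interval. ∎

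## 3. Reduction of Theorem A to a fixed energy

Fix an integer $a\ge1$ with $\operatorname{supp}V_0\subset[-a,a]^d$. Call a site $k$ *interior* if $k+[-5a-5,5a+5]^d\subset\Lambda$. Let $w_l=(1+|l|_\infty)^{-d-1}$. Given $A\geq1$, call $\psi\ne0$ *heavy at $k$* if
$$\sum_lw_{l-k}\,p_l(\psi)\le A\,p_k(\psi).$$
This is a variant of the dominating boxes of [RV].

Fix $k$ and $E$. A real number $s$ is a *root* if $E$ is an eigenvalue of $H_\Lambda$ when $\omega_k$ is replaced by $s$. List each root as many times as the dimension of that eigenspace. Call a root *heavy* if every nonzero vector in the eigenspace is heavy at $k$.

Let $n_k(E,\eta)$ be the number of ordered pairs of different entries of this list that are heavy, lie in $[-2,2]$, and differ by at most $\eta$. It does not depend on $\omega_k$.

**Proposition 3.1.** Given $A$ and $0<E_-<E_0$, there are $C,L_0$ such that
$$\mathbb E\,n_k(E,\eta)\le C/|\log\eta|$$
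for all $L\ge L_0$, interior $k$, $E\in[E_-,E_0]$ and $0<\eta<1/2$.

Sections 4–6 prove this proposition.

**Proof of Theorem A.** If $I\subset(-\infty,E_*/2]$, then (1.4) follows from Theorem B and the Weyl bound. So for large $L$ we may assume $I=[E_c-\delta,E_c+\delta]\subset[E_*/4,E_0]$.

Divide $\Lambda$ into congruent cubes, an odd number per side, of bounded size but large enough that each contains the bump of an interior site. After rescaling, scale-free unique continuation gives $c_0>0$ with
$$\sum_{k\text{ interior}}\pi_k(\psi)\ge3c_0$$
for every real eigenfunction $\psi$ with eigenvalue at most $E_0$.

Put $A_0=\|w\|_{\ell^1}/c_0$ and $\gamma=c_1L^{-d}$. Call an interior site $k$ a *centre* of $\psi$ if
$$\sum_lw_{l-k}\pi_l(\psi)\le A_0\pi_k(\psi)\quad\text{and}\quad\pi_k(\psi)\ge4\gamma.$$
For small $c_1$, each condition fails only on a set of interior sites of $\pi(\psi)$-mass at most $c_0$. Hence
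$$\sum_{k\text{ centre of }\psi}\pi_k(\psi)\ge c_0.\tag{3.1}$$
Take $A=2A_0+1$. If $k$ is a centre of $\psi$ and $\|\pi(\phi)-\pi(\psi)\|_{\ell^1}\le2\gamma$, then $\phi$ is heavy at $k$ and $\pi_k(\phi)\ge2\gamma$.

Set $\eta=\delta/(\gamma V_-)$, $\delta'=C_1\eta/\gamma$ and $I'=[E_c-\delta',E_c+\delta']$, with $C_1$ a large constant. By Proposition 2.2, the event $\Theta_{I'}>\gamma$ contributes at most
$$CL^{8d}\delta^2|\log\delta|^b\le CL^d\delta^{9/8}|\log\delta|^b\tag{3.2}$$
to the left side of (1.4).

Now suppose $\Theta_{I'}\le\gamma$ and $N_I\ge2$. Let $\lambda_j\in I$ be an ordered eigenvalue with real unit eigenfunction $\psi_j$, and let $k$ be a centre of $\psi_j$. Take any $\lambda_m\in I$ and change $\omega_k$ by at most $\eta$. Every unit eigenfunction $\phi$ for the $m$-th eigenvalue of the new operator satisfies $\|(H_\Lambda-E_c)\phi\|\le C\eta$. Hence $\|(1-P_{I'})\phi\|\le C\gamma/C_1$.

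The map $\pi$ is Lipschitz from the unit sphere to $\ell^1$, so for large $C_1$ we get $\|\pi(\phi)-\pi(\psi_j)\|_{\ell^1}\le2\gamma$. All these $\phi$ are therefore heavy at $k$. By the Feynman–Hellmann formula, $\lambda_m$ increases with slope at least $2\gamma V_-$ in $\omega_k$ throughout this range. It thus attains the original value $\lambda_j$ within the range.

Apply this with $m=j$ and with some $m\ne j$. At energy $\lambda_j$, the number $\omega_k$ is then the first entry of a pair counted by $n_k(\lambda_j,\eta)$. Call this event $\mathcal B_{jk}$. For almost every $\omega$ we have $p_k(\psi_j)=\partial_{\omega_k}\lambda_j$, so (3.1) gives
$$N_I\mathbf 1_{N_I\ge2}\mathbf 1_{\Theta_{I'}\le\gamma}\le C\sum_{k\text{ interior}}\sum_j(\partial_{\omega_k}\lambda_j)\,\mathbf 1_{\lambda_j\in I}\,\mathbf 1_{\mathcal B_{jk}}.$$
Change variables from $\omega_k$ to $E=\lambda_j$. The expectation of the right side is at most
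$$C\sum_{k\text{ interior}}\int_I\mathbb E\,n_k(E,\eta)\,dE\le\frac{CL^d\delta}{|\log\eta|}.$$
Since $\eta\le C\delta^{7/8}$, this and (3.2) prove (1.4).

The spacing bound follows by covering when $2\delta\le L^{-8d}$. For larger $\delta$ it is trivial after enlarging $C$. ∎

## 4. Complex couplings and large roots

Translate so that $k=0$, and put $u=V_0^{1/2}$. Divide the other sites into three classes:

* *frozen* sites, with $0<|l|_\infty\le2a+1$;
* *collar* sites, with $2a+2\le|l|_\infty\le4a+4$;
* *far* sites, which are all the rest.

Put $U=\sum_{\rm frozen}\omega_lV_l$, $W=\sum_{\rm collar}V_l$ and $Q=(-3a-4,3a+4)^d$. Let $S'\supset S\supset S''$ be the parts of $Q$ where $|x|_\infty$ exceeds $a$, $a+2$ and $3a+1$ respectively. The set $S'$ is connected and $V_0=0$ on it. Also $W=0$ on $Q\setminus S$, $W\ge V_-$ on $S''$, and the far bumps vanish on $Q$.

For $|t|<4$, $\operatorname{Im}t\ge0$ and $z=(z_l)_{l\text{ far}}$ with $\operatorname{Im}z_l\le0$, define
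$$T(t,z)=-\Delta_\Lambda-E+U+\sum_{\rm collar}(\omega_l-t)V_l+\sum_{\rm far}z_lV_l,\qquad K(t,z)=u\big(T(t,z)-iV_0\big)^{-1}u.$$
The inverse exists: taking imaginary parts shows that a kernel vector vanishes on a ball, and hence everywhere. So $K$ is holomorphic near each such $(t,z)$.

For a compact operator $K$, call $s$ a *root of $K$* if $-1/(s+i)$ is an eigenvalue, and count it with algebraic multiplicity. The roots of $K(t,z)$ are the $s$ for which $T(t,z)+sV_0$ has a kernel. For real parameters they are the roots of Section 3, with at least the multiplicity used there. A kernel vector $\psi$ satisfies
$$\operatorname{Im}s\,\|u\psi\|^2=\operatorname{Im}t\,\langle\psi,W\psi\rangle+\sum_{\rm far}|\operatorname{Im}z_l|\,p_l(\psi).\tag{4.1}$$
Both $\|u\psi\|$ and $\langle\psi,W\psi\rangle$ are positive, by unique continuation. In particular $\operatorname{Im}t>0$ implies $\operatorname{Im}s>0$.

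**Lemma 4.1.** For every $\varepsilon>0$ there is $R_*$ with the following property. For each $U$ and $E\in[E_-,E_0]$ there are $r\in[8,R_*]$ and a harmonic function $\nu\ge0$ on $\mathbb C_+$ such that, for all values of the other parameters:

(a) if $\operatorname{Im}t\ge1/8$, no root lies on $|s|=r$;

(b) if $\operatorname{Im}t>0$, every root with $|s|\ge r$ satisfies $\nu(s)\ge5\operatorname{Im}t$;

(c) $\nu$ extends harmonically across $[-2,2]$, and there $\nu=0$ and $0\le\partial\nu/\partial\operatorname{Im}s\le\varepsilon$.

*Proof.* For $\lambda\in[0,1]$ let $T_0=-\Delta_Q-E+U+\lambda W$, with Dirichlet conditions, and let $\mathfrak t$ be its form. For $s\in\mathbb C_+$ put
$$h(s)=\operatorname{Im}s\,\big\|u(T_0+sV_0)^{-1}\mathbf 1_S\big\|_{HS}^2.$$

We will use the following fact.

(∗) On solutions of $T_0\phi=0$ in $S'$ that vanish on $\partial Q$, restriction from $L^2(S')$ to $L^2(S)$ is trace class, uniformly in the parameters.

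Indeed, by Caccioppoli's inequality, restriction across each of $d+1$ intermediate layers factors through $H^1$. Each factor has singular values $O(n^{-1/d})$, so the product is trace class. Applying (∗) to the adjoint operator shows that $h(s)$ is finite and continuous in $(U,E)$.

*Step 1: every root with $\operatorname{Im}t>0$ satisfies*
$$\operatorname{Im}t\le C_0\,h(s).\tag{4.2}$$
Take $\chi\in C_c^\infty(Q)$ equal to one near $Q\setminus S''$. For a kernel vector $\psi$,
$$(T_0+sV_0)\chi\psi=[-\Delta,\chi]\psi+\sum_{\rm collar}(\lambda-\omega_l+t)V_l\chi\psi.$$
The right side is supported in $S$. By Caccioppoli's inequality in $S''$, its squared norm is at most $C_0\langle\psi,W\psi\rangle$, with $C_0$ independent of $s$. Thus $\operatorname{Im}s\,\|u\psi\|^2\le C_0h(s)\langle\psi,W\psi\rangle$. Now use (4.1).

*Step 2: for suitable $\lambda$, $h(iR)\to0$ as $R\to\infty$.* Let $\mathcal X=\{\phi\in H_0^1(Q):u\phi=0\}$. The eigenvalues of $\mathfrak t$, and of its restriction to $\mathcal X$, form analytic branches in $\lambda$. On a branch that vanishes identically, the Feynman–Hellmann formula gives $W\phi=0$. By unique continuation, all but countably many $\lambda$ therefore have these two properties:

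* $T_0$ is invertible;
* every $\phi\in\mathcal X$ with $\mathfrak t(\phi,\mathcal X)=0$ vanishes on $S'$.

Fix such a $\lambda$.

The compact self-adjoint operator $K_0=uT_0^{-1}u$ is injective on $L^2(\{u>0\})$, because the Laplacian of an $H^2_{\rm loc}$ function vanishes almost everywhere on its zero set. Let $e_j$ be an orthonormal eigenbasis, with eigenvalues $-1/x_j$. The functions $\phi_j=-x_jT_0^{-1}ue_j$ satisfy
$$u\phi_j=e_j,\qquad\mathfrak t(\phi_j,\phi)=-x_j\langle e_j,u\phi\rangle.\tag{4.3}$$
Since $u(T_0+sV_0)^{-1}=(1+sK_0)^{-1}uT_0^{-1}$, we obtain
$$h(s)=\sum_j\alpha_j\frac{\operatorname{Im}s}{|s-x_j|^2},\qquad\alpha_j=\|\phi_j\|_{L^2(S)}^2.\tag{4.4}$$
Only finitely many $x_j$ are positive, as $\mathfrak t$ has finite negative index.

Let $\mathcal L$ be the closed span in $H_0^1(Q)$ of the $\phi_j$ with $x_j<0$. On $\mathcal L$ the form $\mathfrak t$ is nonnegative and is a compact perturbation of the $H^1$ inner product. It is therefore coercive modulo its null space. By (4.3), a null vector $\phi\in\mathcal L$ satisfies $u\phi=0$ and $\mathfrak t(\phi,\mathcal X)=0$, so it vanishes on $S'$. Hence
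$$\|\phi\|^2_{L^2(S')}\le C\,\mathfrak t(\phi,\phi)\qquad(\phi\in\mathcal L).$$
The vectors $|x_j|^{-1/2}\phi_j$ with $x_j<0$ are $\mathfrak t$-orthonormal, so (∗) gives $\sum_j\alpha_j/|x_j|<\infty$. Dominated convergence in (4.4) proves the claim.

*Step 3: choice of $r$ and $\nu$.* Let $\varepsilon'>0$. The pairs $(U,E)$ form a compact set. By Step 2 and continuity, there are finitely many pairs $(\lambda,R)$, with $R\ge8$, such that for each $(U,E)$ one of them makes $T_0$ invertible and $h(iR)<\varepsilon'$. Formula (4.4) holds for that choice. Let $R_*$ be twice the largest $R$.

The measure $\sum_{|x_j|\le4R}\alpha_j\delta_{|x_j|}$ has mass at most $17R\varepsilon'$. By the weak $(1,1)$ inequality, its Hardy–Littlewood maximal function is at most $C\varepsilon'$ at some $r\in[R,2R]$. For $|s|=r$ we have
$$2|s-x_j|^2\ge(\operatorname{Im}s)^2+(r-|x_j|)^2.$$
So the terms of (4.4) with $|x_j|\le4R$ sum to at most $C\varepsilon'$. The other terms sum to at most $Ch(iR)$. For small $\varepsilon'$, (4.2) now gives (a).

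Define
$$\nu(s)=5C_0\operatorname{Im}s\,\Big(\frac{5\varepsilon'}R+\sum_{|x_j|>R/2}\frac{\alpha_j}{|s-x_j|^2}\Big).$$
Since $\sum_{|x_j|\le R/2}\alpha_j\le5R\varepsilon'/4$, we have $\nu\ge5C_0h$ for $|s|\ge R$. This gives (b). For $|s|\le R/4$ the bracket is at most $25\varepsilon'/R$, which gives (c) for small $\varepsilon'$. ∎

From now on fix
$$C_a=(4a+5)^{d+1},\qquad\varepsilon=\frac1{2C_aA},$$
and the corresponding $R_*$, $r$ and $\nu$. For $\operatorname{Im}t>1/8$, let $s_j$ run through the roots in $|s|<r$, and set
$$\mathcal D(t,z)=\prod_{j\ne j'}\frac{s_j-s_{j'}}{2r}.$$
By (a), $\mathcal D$ is holomorphic. Clearly $|\mathcal D|\le1$. Analytic discriminants were used for related purposes in [NNS, DE].

## 5. The discriminant is not identically small

A *direction* is a family $v=(v_l)_{l\text{ far}}$ such that, for some $M$, we have $v_l\in(0,w_l)\cap\mathbb Q$ when $|l|_\infty\le M$ and $v_l=0$ otherwise. There are countably many directions. In the second argument of $K$ or $\mathcal D$, the symbol $\omega$ denotes its restriction to the far sites.

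**Proposition 5.1.** There are a finite set $\mathcal V$ of directions and constants $c,L_0>0$ such that
$$\max_{v\in\mathcal V}|\mathcal D(i,\omega-iv)|\ge c$$
for all $\omega\in[0,1]^{\mathbb Z^d}$, all $E\in[E_-,E_0]$, and all cubes of side $L\ge L_0$ for which $0$ is interior.

### 5.1 A scattering problem with simple roots

Fix $\omega$ and $E=\kappa^2$ with $\kappa>0$. Let $\Lambda_\infty$ be a product of lines and half-lines for which $0$ is interior. Extend functions oddly and potentials evenly across its faces.

Let $R_0=(-\Delta-\kappa^2-i0)^{-1}$ on $\mathbb R^d$. Call $\psi=R_0F$ *outgoing* when $F\in L^2$ has compact support. The asymptotics of the Hankel kernel give
$$\psi(x)=e^{i\kappa|x|}|x|^{-(d-1)/2}\big(f(\hat x)+O_*(|x|^{-1})\big),\qquad\hat x=x/|x|.\tag{5.1}$$
The far field $f$ is real-analytic on the sphere, and $O_*$ means that each derivative gains a further factor $|x|^{-1}$. By Rellich's lemma, $f=0$ implies that $\psi$ has compact support.

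Let $Z$ be the set of finitely supported $z$ with entries in $\mathbb C_-\cup\{0\}$. For $z\in Z$ put
$$q_z=U-iV_0+\sum_{\rm collar}(\omega_l-i)V_l+\sum_{\rm far}z_lV_l.$$
An outgoing solution of $(-\Delta-E+q_z)\psi=0$ satisfies $\kappa\|f\|^2=\int\operatorname{Im}q_z\,|\psi|^2$, by Green's formula. Since $\operatorname{Im}q_z\le-V_0$, it vanishes on a ball and hence everywhere.

The Fredholm alternative thus gives the outgoing resolvent $G=R_0(1+q_zR_0)^{-1}$. We regard it as acting on functions on $\Lambda_\infty$. Its kernel is symmetric. Put $K_{\rm out}(z)=uGu$.

**Lemma 5.2.** For some $z\in Z$, all roots of $K_{\rm out}(z)$ in $|s|\le R_*$ are simple.

*Proof.* Choose a circle $|s|=r'>R_*$ that avoids the roots for $z=0$. Consider those $z\in Z$ for which it still avoids the roots and encloses the same total multiplicity. Among them, choose one that maximizes the number of distinct roots inside. Write $K=K_{\rm out}(z)$, and suppose some root $s_0$ inside is multiple.

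By maximality, $s_0$ does not split when we add $\tau_1V_l+\tau_2V_{l'}$ to $q_z$, for any far $l,l'$ and small $\tau_1,\tau_2\in\mathbb C_-$. Not splitting is an analytic condition on the corresponding finite-dimensional Riesz block. It therefore holds for all small complex $\tau_1,\tau_2$. We construct a perturbation of this form that does split $s_0$.

*The leading pole.* Put $\sigma=s+i$ and $\sigma_0=s_0+i$. The outgoing resolvent for the potential $q_z+\sigma V_0$ is
$$G(\sigma)=G-\sigma Gu(1+\sigma K)^{-1}uG.$$
It has a pole of some order $n\ge1$ at $\sigma_0$. The leading coefficient $P$ has finite rank and symmetric kernel. Its range consists of outgoing solutions of $(-\Delta-E+q_z+\sigma_0V_0)\psi=0$. Diagonalizing a complex symmetric form, we can write
$$P(x,y)=\sum_{j=1}^m\psi_j(x)\psi_j(y)$$
with linearly independent solutions $\psi_j$. By Rellich's lemma and unique continuation, their far fields $f_j$ are linearly independent. Put $\mathbf f=(f_1,\dots,f_m)^T$.

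*A distant bump is almost of rank one.* We can write $V_0=(\Delta+4\kappa^2)^p\tilde V$, where $p\ge0$, $\tilde V\in L^2$ has compact support, and the Fourier transform of $\tilde V$ does not vanish identically on $|\xi|=2\kappa$. Indeed, whenever the transform vanishes on that sphere, Rellich's lemma at wave number $2\kappa$ lets us remove one factor $\Delta+4\kappa^2$. The process stops because $\hat V_0$ is real-analytic and nonzero.

Let $\Gamma$ be the set of unit vectors $\theta$ in the interior of the asymptotic cone of $\Lambda_\infty$ for which $\int\tilde V(y)e^{2i\kappa\theta\cdot y}dy\ne0$. It is open, and it is nonempty by analyticity.

For smooth $F$ on the sphere, $\Delta+4\kappa^2$ maps $e^{2i\kappa|x|}|x|^{-\alpha}(F(\hat x)+O_*(|x|^{-1}))$ to
$$2i\kappa(d-1-2\alpha)\,e^{2i\kappa|x|}|x|^{-\alpha-1}\big(F(\hat x)+O_*(|x|^{-1})\big)$$
whenever $\alpha\ge d-1$. The coefficient is nonzero. Apply this $p$ times to $\psi_j\psi_{j'}$, using (5.1), and integrate by parts. As $|l|\to\infty$ with $l/|l|\to\theta\in\Gamma$, we obtain
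$$\Big(\int V_l\psi_j\psi_{j'}\Big)_{j,j'}=c_l\big(\mathbf f(\theta)\mathbf f(\theta)^T+o(1)\big),\qquad c_l\ne0.\tag{5.2}$$

If $\mathbf f(\theta)^T\mathbf f(\theta)\ne0$ for some $\theta\in\Gamma$, then $\mathbf f(\theta)\mathbf f(\theta)^T$ has a simple nonzero eigenvalue. Otherwise, independence and analyticity give $\theta,\theta'\in\Gamma$ with $\beta=\mathbf f(\theta)^T\mathbf f(\theta')\ne0$. Then $\mathbf f(\theta)\mathbf f(\theta)^T+\mathbf f(\theta')\mathbf f(\theta')^T$ has the simple eigenvalues $\pm\beta$.

In either case, (5.2) gives a complex combination $\tilde q$ of at most two far bumps such that the matrix $(\int\tilde q\psi_j\psi_{j'})$ has a simple nonzero eigenvalue. With $B=\operatorname{supp}\tilde q$, the same holds for the operator $\mathbf 1_BP\tilde q$.

*The perturbation $\tau\tilde q$ splits $s_0$.* Suppose first that $n\ge2$. Near $\sigma_0$, the operator $\mathbf 1_BG(\sigma)\tilde q$ has an eigenvalue $(\sigma-\sigma_0)^{-n}y(\sigma)$, where $y$ is holomorphic and $y(\sigma_0)\ne0$. Every solution of
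$$(\sigma-\sigma_0)^n=-\tau y(\sigma)$$
gives a root of the perturbed problem. For small $\tau\ne0$ there are $n$ distinct solutions near $\sigma_0$.

Suppose now that $n=1$. Since $uG(\sigma)u=K(1+\sigma K)^{-1}$, the eigenvalue $-1/\sigma_0$ of $K$ is semisimple. Its Riesz projection $\Pi$ has rank at least two, and $P=\sigma_0^2Gu\Pi uG$. The first-order eigenvalue shifts are the eigenvalues of $-\Pi uG\tilde qGu\Pi$ on $\operatorname{ran}\Pi$. The nonzero ones agree, with multiplicity, with those of $-\sigma_0^{-2}\mathbf 1_BP\tilde q$. One of them is simple, so the shifts are not all equal.

In both cases the root splits, a contradiction. ∎

### 5.2 Weak absorption selects the outgoing solution

We need an a priori bound. On a cube or on $\Lambda_\infty$, suppose $\psi\in H_0^1$ solves $(T(i,z)-iV_0)\psi=uf$ with $z$ bounded. Then
$$\|\psi\|_{L^2(Q)}^2+\langle\psi,W\psi\rangle+\sum_{\rm far}|\operatorname{Im}z_l|\,p_l(\psi)\le C\|f\|^2.\tag{5.3}$$
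Taking imaginary parts bounds the last two terms. For the first, use the standard Carleman bound $\|\phi\|\le C\|(-\Delta+q)\phi\|$, valid for $\phi\in H^2$ compactly supported in $Q$, with $C$ depending only on $Q$ and $\|q\|_\infty$. Apply it to $\phi=\chi\psi$, with $\chi$ as in Lemma 4.1.

For $z\in Z$ and $0<\epsilon<1$, let $K_\epsilon$ be $K(i,z-i\epsilon)$ on $\Lambda_\infty$, where $i\epsilon$ is subtracted at every far site. The inverse in its definition exists. Indeed, the potential has imaginary part at most $-\epsilon V_-$ outside a compact set, so the operator is Fredholm of index zero, and it is injective by (5.3).

**Lemma 5.3.** $K_\epsilon\to K_{\rm out}(z)$ in norm as $\epsilon\to0$.

*Proof.* As $K_{\rm out}(z)$ is compact, it suffices to show that $K_\epsilon f_\epsilon\to K_{\rm out}(z)f$ along any sequence $\epsilon\to0$ with $f_\epsilon\rightharpoonup f$. Let $\psi_\epsilon$ be the corresponding solutions, extended to $\mathbb R^d$. They satisfy
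$$(-\Delta-\kappa^2-i\epsilon V)\psi_\epsilon=F_\epsilon:=uf_\epsilon-\Big(q_z+i\epsilon\sum_{l\text{ not far}}V_l\Big)\psi_\epsilon.$$
By (5.3), $\|\psi_\epsilon\|\le C\epsilon^{-1/2}$, and the $F_\epsilon$ are bounded in $L^2$ with a common compact support. Pass to a subsequence with $F_\epsilon\rightharpoonup F$. Note that
$$\|(-\Delta-\kappa^2)\psi_\epsilon\|\le C.\tag{5.4}$$

We claim that $\psi_\epsilon\to R_0F$ in distributions. Let $\bar V$ be the mean of $V$. For $\phi\in C_c^\infty$ put $g_\epsilon=(-\Delta-\kappa^2-i\epsilon\bar V)^{-1}\phi$. Then
$$\int\phi\psi_\epsilon=\int g_\epsilon F_\epsilon+i\epsilon\int(V-\bar V)g_\epsilon\psi_\epsilon.\tag{5.5}$$
The first term tends to $\int\phi R_0F$. We show that the second tends to zero.

The Hankel asymptotics give
$$|g_\epsilon|\le Cm_\epsilon,\qquad|\nabla g_\epsilon-i\kappa\hat xg_\epsilon|\le C(\epsilon+\langle x\rangle^{-1})m_\epsilon,\qquad m_\epsilon:=\langle x\rangle^{-(d-1)/2}e^{-c\epsilon|x|}.$$
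For bounded $Y$ define the seminorm $\|Y\|_*=\limsup_{\epsilon\to0}\epsilon^{1/2}\|Ym_\epsilon\|$. By Cauchy–Schwarz, $\limsup|\epsilon\int Yg_\epsilon\psi_\epsilon|\le C\|Y\|_*$.

If $Y$ is a bounded periodic function times a Riemann integrable function of $\hat x$, then $\|Y\|_*$ is a constant times the product of their $L^2$ norms on the unit cell and on the sphere. On each reflected copy of $\Lambda_\infty$, the function $V-\bar V$ is periodic with mean zero. Hence it can be approximated in $\|\cdot\|_*$ by finite sums of functions
$$Y=e^{i\xi\cdot x}\big(|\xi|^2+2\kappa\,\xi\cdot\hat x\big)\beta(x),\qquad\xi\in2\pi\mathbb Z^d\setminus\{0\},$$
where $\beta$ is smooth, vanishes near $0$, and is homogeneous of degree zero near infinity. Here we use that $|\xi|^2+2\kappa\xi\cdot\hat x$ vanishes only on a null subset of the sphere, since $d\ge2$.

For such $Y$, differentiation gives
$$(-\Delta-\kappa^2)(e^{i\xi\cdot x}\beta g_\epsilon)=Yg_\epsilon+O\big((\epsilon+\langle x\rangle^{-1})m_\epsilon\big),$$
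and the error is bounded in $L^2$. Integrating by parts and using (5.4), we get $\int Yg_\epsilon\psi_\epsilon=O(\epsilon^{-1/2})$. So the last term of (5.5) tends to zero, and the claim follows.

By (5.4) and elliptic regularity, $\psi_\epsilon\to\psi:=R_0F$ in $L^2_{\rm loc}$. Hence $F=uf-q_z\psi$, which means $\psi=Guf$. ∎

### 5.3 Proof of Proposition 5.1

Suppose the proposition fails. Then there are $(\Lambda_n,\omega^n,E_n)$, with sides tending to infinity, whose discriminants satisfy $\mathcal D_n(i,\omega^n-iv)\to0$ for every direction $v$. Pass to a subsequence along which $E_n\to E$, $\omega^n\to\omega$ coordinatewise, and each face of $\Lambda_n$ converges or escapes to infinity. The limit domain $\Lambda_\infty$ is as in §5.1.

Fix $M$. Keep $z_l=\omega_l^n$ for $|l|_\infty>M$, and regard $\mathcal D_n(i,z)$ as a function of the finitely many remaining $z_l\in\mathbb C_-$. These functions form a normal family. Every limit vanishes at the points $\omega-iv$, for $v$ in a dense subset of an open real box, and so it vanishes identically. Thus the functions converge to zero locally uniformly.

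Take $z\in Z$ from Lemma 5.2 for the limit data. By Lemma 5.3, fix $\epsilon$ so that all roots of $K_\epsilon$ in $|s|\le R_*$ are simple. Define
$$z_l^n=z_l-i\epsilon\quad(|l|_\infty\le M_n),\qquad z_l^n=\omega_l^n\quad(|l|_\infty>M_n).$$
If $M_n\to\infty$ slowly enough, the preceding paragraph gives
$$\mathcal D_n(i,z^n)\to0.\tag{5.6}$$

On the other hand, $K_n(i,z^n)\to K_\epsilon$ in norm. To see this, let $f_n\rightharpoonup f$ and extend the corresponding solutions by zero. By (5.3), they are bounded in $L^2(\{|x|_\infty\le M_n-a\})$, uniformly in $n$. By Caccioppoli's inequality they are bounded in $H^1$ on slightly smaller cubes. Each $L^2_{\rm loc}$ limit lies in $H_0^1(\Lambda_\infty)$ and solves the limiting equation, which has a unique solution. So $K_n(i,z^n)f_n\to K_\epsilon f$.

For large $n$, the roots of $K_n(i,z^n)$ in $|s|\le R_*$ are therefore simple, bounded in number, and uniformly separated. This contradicts (5.6). ∎

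## 6. Return to real couplings: proof of Proposition 3.1

Fix $v\in\mathcal V$ and $\omega\in[0,1]^{\mathbb Z^d}$ with $|\mathcal D(i,\omega-iv)|\ge c$. For real $x$, let $\omega(x)$ be the configuration obtained by subtracting $x$ at each collar site and $xv_l$ at each far site. We claim that
$$\int_{-1}^1n_0\big(E,\eta;\omega(x)\big)\,dx\le\frac C{|\log\eta|}.\tag{6.1}$$

For $t=x+iy$, let $s_j(t)$ be the roots of $K(t,\omega-tv)$. They are the zeros in $s$ of a regularized Fredholm determinant that is holomorphic in $(s,t)$ and equals one at $s=-i$. Consider the region $|s|\le r$, $|t|\le3$, $y\ge0$. By Weierstrass preparation, the roots there are locally holomorphic away from finitely many values of $t$. At those values they have Puiseux expansions.

Below, $\sum$ runs over ordered pairs $j\ne j'$ of roots in $|s|<r$.

*An interior bound.* The function $t\mapsto\log|\mathcal D(t,\omega-tv)|$ is subharmonic and nonpositive on $\{|t|<4,\ y>1/8\}$. It is bounded below at $t=i$. Its $L^1$ norm on $\mathcal K=\{|t|\le3,\ y\ge1/4\}$ is therefore uniformly bounded.

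For each pair define
$$\ell=\frac12\log\frac{4r^2+\eta^2}{|s_j-s_{j'}|^2+\eta^2}.$$
This function is superharmonic, and $0\le\ell\le\log(2r/|s_j-s_{j'}|)$. Hence
$$\int_{\mathcal K}\sum\ell\ dx\,dy\le C.\tag{6.2}$$

*A barrier.* Put
$$g(t)=y(4-x^2+y-y^2),\qquad\varphi=g(t)-\nu(s_j)-\nu(s_{j'}).$$
In the upper half-plane $g\le5y$, and $g>0$ only where $|t|<3$. By Lemma 4.1(b), $\varphi\le0$ if either root has modulus at least $r$. Also $\Delta\varphi=\Delta g=2-8y$, which is nonnegative for $y\le1/4$.

Let $\Phi$ be smooth and convex, with $\Phi=0$ on $(-\infty,1]$ and $\Phi'=1$ on $[2,\infty)$. Put $\Phi_\tau=\tau\Phi(\cdot/\tau)$ for $\tau>0$. The support of $\Phi_\tau(\varphi)$ stays away from $y=0$, from $|t|=3$, and from the circles $|s_j|=r$ and $|s_{j'}|=r$. Green's formula, summed over pairs, gives
$$\int\sum\ell\,\Delta\Phi_\tau(\varphi)=\int\sum\Phi_\tau(\varphi)\,\Delta\ell\le0.$$
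The branch values contribute no boundary terms, since both functions are smooth in a Puiseux variable. Expanding the Laplacian and using (6.2), we get
$$\int\sum\ell\,\Phi_\tau''(\varphi)|\nabla\varphi|^2\le\int\sum\ell\,\Phi_\tau'(\varphi)(8y-2)\le22\int_{\mathcal K}\sum\ell\le C.\tag{6.3}$$

*Boundary values.* Let $x\in[-1,1]$ not be a branch value, and let $s_j(x)\in[-2,2]$ be heavy. Divide (4.1) by $y$ and let $y\downarrow0$. A subsequence of the normalized kernel vectors converges to a kernel vector at $x$, which is heavy. Since $C_aw_l\ge1$ on the collar and $v_l\le w_l$, we obtain
$$0\le s_j'(x)\le C_aA.$$
For a pair counted by $n_0(E,\eta;\omega(x))$, Lemma 4.1(c) therefore gives
$$\varphi(x)=0,\qquad\partial_y\varphi(x)\ge3-2\varepsilon C_aA=2,\qquad\ell(x)\ge|\log\eta|.$$
As $\tau\to0$, $\Phi_\tau''$ is an approximate identity on the positive half-line. So, in the lower limit, each such pair contributes at least $2|\log\eta|$ to the $y$-integral on the left of (6.3). All other terms are nonnegative. Fatou's lemma proves (6.1).

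*Averaging.* Condition on the frozen variables. By Proposition 5.1, the finitely many events
$$\Omega_v=\{|\mathcal D(i,\omega-iv)|\ge c\},\qquad v\in\mathcal V,$$
cover the configuration space. For a given $v$, condition also on all variables that the line $\omega(x)$ does not move. The remaining variables have a bounded density on a unit cube of fixed dimension.

On each line in this direction that meets $\Omega_v$, choose the base point $\omega$ in $\Omega_v$. The part of the line inside the unit cube has $|x|\le1$. Fubini's theorem and (6.1) give $\mathbb E[n_0\mathbf 1_{\Omega_v}]\le C/|\log\eta|$. Summing over $v$ proves Proposition 3.1, and with it Theorem A. ∎

## 7. Proof of Theorem C

Take $E_0>\max(\sup J,0)+1$.

### Simplicity

We adapt the argument of Klein and Molchanov [KM], using the factor $L^d$ in (1.4).

By (1.5), almost surely every vector $\mathbf 1_{\{\lambda\}}(H)\chi_yf$ with $\lambda\in J$ and $y\in\mathbb Z^d$ decays exponentially. These vectors span a dense subspace of the eigenspace. A multiple eigenvalue therefore has two orthonormal, exponentially decaying eigenfunctions.

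Fix $m\in\mathbb N$. Let $\mathcal E_k$ be the event that $H$ has orthonormal eigenfunctions $\psi_1,\psi_2$ with a common eigenvalue $\lambda\in\bar J$ such that
$$\|\langle x-k\rangle^{10d}\psi_j\|\le m\quad(j=1,2),\qquad p_k(\psi_1)\ge1/m.$$
By compactness this event is closed in the product topology. Its probability does not depend on $k$. Unique continuation gives $p_0(\psi_1)>0$ for every eigenfunction, so it suffices to prove $\mathbb P(\mathcal E_0)=0$ for every $m$.

Let $\Lambda=(-L/2,L/2)^d$, $\delta=L^{-9d}$ and $|k|_\infty\le L/4$. On $\mathcal E_k$, cutting off $\psi_1,\psi_2$ gives approximate eigenfunctions of $H_\Lambda$ with error $O(L^{-10d})$. They lie within $O(L^{-d})$ of $\operatorname{ran}P_{[\lambda-\delta,\lambda+\delta]}$.

Consider the intervals $I_n=[(n-2)\delta,(n+2)\delta]$ that meet $\bar J$. For large $L$, one of them has $N_{I_n}\ge2$ and $\operatorname{tr}(V_kP_{I_n})\ge1/(2m)$. Sum over $k$ and apply Theorem A:
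$$\frac{cL^d}{m}\,\mathbb P(\mathcal E_0)\le V_+\sum_n\mathbb E\big[N_{I_n}\mathbf 1_{N_{I_n}\ge2}\big]\le\frac{CL^d}{\log L}.$$
Letting $L\to\infty$ gives $\mathbb P(\mathcal E_0)=0$.

### Poisson statistics

We follow the scheme of [M]; see also [DE, §6].

*A local Wegner bound.* For cubes of side at most $L$ and intervals $I\subset(-\infty,E_0]$ with $|I|\le1/2$,
$$\mathbb E\operatorname{tr}(\chi_xP_I)\le C|I|\log^{d+1}(L^d/|I|).\tag{7.1}$$
Indeed, $\int_0^1\operatorname{tr}(V_kP_I)\,d\omega_k=\int_I\xi(\lambda)\,d\lambda$, where $\xi(\lambda)$ counts the eigenvalues that cross $\lambda$ as $\omega_k$ goes from $0$ to $1$. Let $H^0$ be the operator with $\omega_k=0$. For almost every $\lambda$, $\xi(\lambda)$ is the number of eigenvalues $\le-1$ of $V_k^{1/2}(H^0-\lambda)^{-1}V_k^{1/2}$. Lemma 2.1(b) gives
$$\xi(\lambda)\le C\log^{d+1}\big(2+1/\operatorname{dist}(\lambda,\sigma(H^0))\big).$$
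Integrating with the Weyl bound, and using $V\ge V_-$, yields (7.1).

*Independent boxes.* Divide $\Lambda$ into congruent cubes of side $\ell\asymp L^{1/10}$. Shrink each by $a+1$ on every side, to obtain cubes $U_j$. The operators $H_{U_j}$ are independent. For $f\in C_c^\infty(\mathbb R)$, put $f_L(\lambda)=f(L^d(\lambda-E))$ and $X_j(f)=\operatorname{tr}f_L(H_{U_j})$. We claim that
$$\mathbb E\Big|\operatorname{tr}f_L(H_\Lambda)-\sum_jX_j(f)\Big|\to0,\qquad\sum_j\mathbb EX_j(f)\to n(E)\int f.\tag{7.2}$$

For nonreal $z$ near $E$ and every $K$,
$$\mathbb E\|\chi_x(H_{U_j}-z)^{-1}\chi_y\|\le C_K|\operatorname{Im}z|^{-1}\big(1+\operatorname{dist}_{U_j}(x,y)\big)^{-K}.$$
To see this, insert a smooth energy cutoff that is supported in $J$ and equals one near $E$. The part with the cutoff is bounded by (1.5). The remainder is a smooth symbol of $H_{U_j}$, uniformly in $z$. It decays faster than any power by the Combes–Thomas estimate and the Helffer–Sjöstrand formula, as in [GK].

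Call $x\in\mathbb Z^d\cap U_j$ a *bulk point* if $\operatorname{dist}(x,\partial U_j)\ge\sqrt\ell$. For such $x$, and for $H'=H_\Lambda$ or $H'=H$, put
$$Y=\chi_x\big(f_L(H_{U_j})-f_L(H')\big)\chi_x.$$
The geometric resolvent identity and the Helffer–Sjöstrand formula give $\mathbb E\|Y\|=O(L^{-K})$ for every $K$. By Lemma 2.1(a), the square roots of the singular values of $Y$ have a bounded sum. Hence the trace norm satisfies $\|Y\|_1\le C\|Y\|^{1/2}$, and the total error from bulk points tends to zero.

There are $O(L^d\ell^{-1/2})$ other cells. By (7.1), they contribute $O(\ell^{-1/2}\log^{d+1}L)$. Finally, $\mathbb E\operatorname{tr}\chi_xf_L(H)\chi_x=\int f_L\,d\mathcal N$, and integration by parts gives $L^d\int f_L\,d\mathcal N\to n(E)\int f$. This proves (7.2).

*The limit.* Let $f\ge0$ and $g=1-e^{-f}\in C_c^\infty$. The support of $f_L$ lies in an interval $I$ of length $CL^{-d}$, which is at most $\ell^{-8d}$ for large $L$. Let $N_j$ count the eigenvalues of $H_{U_j}$ in $I$.

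If $N_j\le1$, then $1-e^{-X_j(f)}=X_j(g)$. Theorem A therefore gives
$$\sum_j\mathbb E\big|1-e^{-X_j(f)}-X_j(g)\big|\le\sum_j\mathbb E\big[N_j\mathbf 1_{N_j\ge2}\big]\le\frac C{\log L}.$$
Also $\max_j\mathbb EN_j\to0$ by (7.1). Independence and (7.2) now yield
$$\mathbb E\,e^{-\operatorname{tr}f_L(H_\Lambda)}=\prod_j\mathbb E\,e^{-X_j(f)}+o(1)\longrightarrow\exp\Big(-n(E)\int(1-e^{-f})\Big).$$
This is the Laplace functional of the Poisson process of intensity $n(E)\,dx$. ∎
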